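\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{Trilinear sums and the hybrid Weyl bound for $\mathrm{GL}_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a holomorphic or Maass newform of level $D$, let $\chi$ be a primitive
character to an arbitrary modulus $q$ prime to $D$, and put $T=1+|t|$. We prove that
\[
L(1/2+it,g\otimes\chi)\ll_{g,\eps}(qT)^{\eps}\big(q^{3/8}T^{1/6}+q^{1/3}T^{1/3}\big).
\]
In particular, the Weyl bound $(qT)^{1/3+\eps}$ holds for every such modulus $q\le T^4$,
including primes. It holds for all $t$ when $q$ is squarefree and has a divisor between
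$q^{1/5}$ and $q^{1/3}$. The proof treats the off-diagonal part of an amplified second
moment as a trilinear sum.
\end{abstract}

\keywords{amplification, trilinear sums, subconvexity, hybrid bounds}
\subjclass[2020]{11F66, 11M41, 11L40, 11T23}
\maketitle

\section{Introduction}

The amplification method of Duke, Friedlander and Iwaniec \cite{DFI} bounds an $L$-value
by placing it in a family, weighted so that the chosen member dominates. For the twist of
a modular form $g$ by a character $\chi$ modulo $q$, Bykovski\u{\i} \cite{By} took as
the family all forms of level $q$. His method was extended to general newforms by Blomer
and Harcos \cite{BH}, and to trace functions by Fouvry, Kowalski and Michel \cite{FKM}.
In these works the off-diagonal part of the second moment becomes a sum over integer
matrices. Each matrix is estimated separately, and the outcome is the Burgess exponent
$3/8$. The natural next goal is the hybrid Weyl bound
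\begin{equation}\label{weyl}
L(1/2+it,g\otimes\chi)\ll_{g,\eps}Q^{1/3+\eps},\qquad Q=qT,\quad T=1+|t|.
\end{equation}

In this paper we prove \eqref{weyl} for all $q\le T^4$ by finding cancellation among the
matrices. The idea is the following. Suppose that $q$ is prime and that the amplifier has
length $L$. Up to harmless weights, the method gives
\[
|L(1/2+it,g\otimes\chi)|^2\ll \frac qL+\frac{q^{1/2}}{L^3T}
\Big|\sum_{\ell\asymp L^2}\alpha_\ell
\sum_{\substack{ad-bc=\ell\\ |bc|\ll (LT)^2}}\beta(a,d)\gamma(b,c)K(ad,bc)\Big|,
\]
where $K$ is a normalized character sum modulo $q$. All the oscillation caused by $t$
lies in $\beta(a,d)$. In the variables $m=ad$, $n=bc$ and $\ell=m-n$ this is a trilinear
sum, and the effect of $t$ is to make $m$ and $n$ longer than $\ell$ by a factor $T^2$.
We remove $\beta$ and $\gamma$ by Cauchy--Schwarz and then use this extra length.

To state the trilinear estimate, let $\chi_2$ be a primitive character to a cube-free
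modulus $q_2$. If $(mn(m-n),q_2)=1$, define
\begin{equation}\label{Kdef}
K(m,n)=q_2^{-1/2}\sum_{y\bmod q_2}\chi_2(y(y+1))\overline{\chi_2}(my+n),
\end{equation}
and otherwise put $K(m,n)=0$.

\begin{proposition}\label{trilinear}
Let $R\ge1$. Let $\mathcal A$ be an arithmetic progression of $B$ integers, with diameter
$O(R)$ and common difference prime to $q_2$. For any complex numbers
$\alpha_h,\beta_m,\gamma_n$ of modulus at most $1$, we have
\[
\sum_{h\in\mathcal A}\sum_{|n|\le R}\alpha_h\beta_{n+h}\gamma_nK(n+h,n)
\ll_\eps q_2^{\eps}BR\Big(\frac1B+\frac{q_2^{1/2}}{R}+\frac1{q_2^{1/2}}\Big)^{1/4}.
\]
\end{proposition}

Related complete sums over finite fields were estimated by Bourgain and Chang \cite{BC}
and by Dong, Li and Sawin \cite{DLS}. Like them, we combine Cauchy--Schwarz with the
Riemann hypothesis over finite fields.

From now on $g$ is a holomorphic newform of weight $\kappa$, or a Maass newform of weight
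$\kappa=0$, of level $D$ and nebentypus $\xi$, with normalized Hecke eigenvalues
$\lambda_g(n)$. The character $\chi$ is primitive modulo $q$, and $(q,D)=1$. Implied
constants may depend on $g$ and $\eps$. Without any amplifier our method gives a
$\mathrm{GL}_2$ analogue of the hybrid bound of Heath-Brown \cite{HB}.

\begin{theorem}\label{divisor}
Let $q_1\mid q$ and $q_1\le Y\le q_1T$. Then
\[
L(1/2+it,g\otimes\chi)\ll Q^{\eps}\big((Q/Y)^{1/2}+(QY)^{1/4}\big).
\]
\end{theorem}

This has Weyl strength only at $Y=Q^{1/3}$. With an amplifier and
Proposition \ref{trilinear}, that single value is replaced by the interval
$Q^{1/5}\le Y\le Q^{1/3}$.

\begin{theorem}\label{factor}
Let $q=q_1q_2$, where $(q_1,q_2)=1$, $q_2$ is cube-free and $q_1\le Q^{1/3}$. Then
\[
L(1/2+it,g\otimes\chi)\ll Q^{\eps}\big(q_2^{3/8}(q_1T)^{1/6}+Q^{1/3}\big).
\]
In particular, \eqref{weyl} holds if moreover $q_1T\ge Q^{1/5}$.
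\end{theorem}

Together these two theorems cover all moduli and give our main result.

\begin{theorem}\label{main}
For every primitive character $\chi$ modulo $q$ with $(q,D)=1$ and every real $t$, we have
\[
L(1/2+it,g\otimes\chi)\ll_{g,\eps}(qT)^{\eps}\big(q^{3/8}T^{1/6}+q^{1/3}T^{1/3}\big).
\]
In particular, the Weyl bound \eqref{weyl} holds whenever $q\le T^4$.
\end{theorem}

\begin{proof}
Put $\mathcal B=\max\{Q^{2/3},q^{3/4}T^{1/3}\}$, $U=q/\mathcal B$ and $U'=\mathcal B^2/Q$.
Then $U\le Q^{1/3}\le U'$ and $U^2\le U'$. If $q$ has a divisor $q_1\in[U,U']$, we apply
Theorem \ref{divisor} with $Y=\min\{q_1T,U'\}$, for which $Q/Y\le\mathcal B$ and
$(QY)^{1/2}\le\mathcal B$.

Suppose there is no such divisor, so that $U>1$. Let $q_1$ be the largest divisor of $q$
composed of primes $p\le U'$. All these primes are less than $U$. If $q_1\ge U$, then
multiplying them in one at a time would produce a divisor in $[U,U^2]$. Hence
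$q_1<U\le Q^{1/3}$. The prime factors of $q_2=q/q_1$ exceed $q^{1/3}$, so $q_2$ is
cube-free and Theorem \ref{factor} applies.
\end{proof}

Theorem \ref{factor} also has consequences for bounded $t$.

\begin{corollary}
Let $q$ be squarefree. Then \eqref{weyl} holds for all real $t$ if $q$ has a divisor in
$[q^{1/5},q^{1/3}]$. This is the case whenever $q$ has no prime factor larger than $q^{1/3}$.
\end{corollary}

\begin{proof}
Only the last assertion needs proof. If it fails for $q$, all primes dividing $q$ are less
than $q^{1/5}$. Write $q$ as a product of as few factors less than $q^{1/5}$ as possible.
There are at least six factors. The product of any two is at least $q^{1/5}$, and hence
exceeds $q^{1/3}$. Three disjoint pairs then have product larger than $q$, which is absurd.
\end{proof}

Hybrid subconvex bounds for $L(s,g\otimes\chi)$ were obtained by Blomer and Harcos
\cite{BH}, Munshi \cite{Mu}, Wu \cite{Wu} and Kuan \cite{Ku}, and Yang \cite{Ya} proved
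the Burgess bound $Q^{3/8+\eps}$. For prime $q$, the best earlier result known to us is
that of Fan and Sun \cite{FS}, who used a Bessel $\delta$-method to show that
\begin{equation}\label{FSbound}
L(1/2+it,g\otimes\chi)\ll Q^{\eps}q^{3/8}T^{1/3}.
\end{equation}
Theorem \ref{main} saves a factor $\min\{T^{1/6},q^{1/24}\}$ over \eqref{FSbound} and does
not require $q$ to be prime.

The Weyl bound was known for $q=1$ by Good \cite{Go}; for forms of level one and $q=1$,
Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} have gone beyond it. It was also known
for powers of a fixed prime and for prime powers $p^{3k}$, by Blomer and Mili\'cevi\'c
\cite{BM}, Munshi and Singh \cite{MS} and Gao, Luo and Qi \cite{GLQ}. The cubic moment
method of Conrey and Iwaniec \cite{CI}, Young \cite{Yo} and Petrow and Young \cite{PY}
gives it for certain self-dual central values. That method relies on their nonnegativity,
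which is not available here.

We do not reach \eqref{weyl} when $q$ is prime and $T$ is smaller than $q^{1/4}$. For prime
$q$ and bounded $t$, Theorem \ref{main} gives only the Burgess bound.

\section{Trilinear sums with a hypergeometric kernel}

This section contains the proof of Proposition \ref{trilinear}. We write $e(x)=e^{2\pi ix}$.
The algebraic input is a bound for a sum of products, of the kind studied in \cite{FKM2}.

\begin{lemma}\label{correlation}
Let $m_1,m_2,n_1,n_2,\tau$ be integers and put $K_{ij}(z)=K(z+m_i,z+n_j)$. Then
\[
\sum_{z\bmod q_2}K_{11}(z)\overline{K_{12}(z)}\,\overline{K_{21}(z)}K_{22}(z)
e\Big(\frac{\tau z}{q_2}\Big)\ll q_2^{1/2+\eps}(m_1-m_2,q_2)(n_1-n_2,q_2).
\]
\end{lemma}

\begin{proof}
By the Chinese remainder theorem it suffices to treat $q_2=p^k$, with $p$ odd and $k\le2$,
with an absolute constant and $\eps=0$. We write $\chi$ for $\chi_2$.
Lemma \ref{local}(1) with $(a,b,c,d)=(m,n,1,1)$ gives $K\ll1$. So the trivial bound is enough
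if $p\mid(m_1-m_2)(n_1-n_2)$. If $m_i\equiv n_j\bmod p$ for some $i,j$, the sum vanishes. We
may therefore assume that $m_1,m_2,n_1,n_2$ are distinct modulo $p$, and we must obtain the
bound $O(p^{k/2})$.

\smallskip
Case 1. $k=1$. For $w\in\mathbb F_p^\times$ put
\[
\mathrm{Hyp}(w)=\sum_{\substack{x_1,x_2,y_1,y_2\in\mathbb F_p^\times\\ x_1x_2=wy_1y_2}}
\overline\chi^2(x_2)\chi(y_1y_2)e\Big(\frac{x_1+x_2-y_1-y_2}{p}\Big).
\]
On substituting $x_1=wyy_1$ and $x_2=y_2/y$, the sums over $y_1,y_2$ become Gauss sums, and
$\mathrm{Hyp}(w)=p\sum_y\chi(y(1-y))\overline\chi(1-wy)$. Hence
\[
K(m,n)=\overline\chi(-n)p^{-3/2}\mathrm{Hyp}(m/n)\qquad\text{if } p\nmid mn(m-n).
\]
The factors $\overline\chi(-n)$ cancel in our product.

The lists $(1,\overline\chi^2)$ and $(\overline\chi,\overline\chi)$ are disjoint. By Katz
\cite[Theorem 8.4.2]{Ka}, the function $-p^{-3/2}\mathrm{Hyp}$ is the trace function of a lisse
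sheaf $\mathcal H$ of rank two on $\mathbb P^1\setminus\{0,1,\infty\}$, which is tame,
geometrically irreducible and pure of weight zero. Its local monodromy at $0$ has one Jordan
block for each distinct character in the first list, so it is not scalar. Its local monodromy
at $\infty$ is a character of finite order times a unipotent Jordan block of size two.

Let $\mathcal F_{ij}$ be the pull-back of $\mathcal H$ by $z\mapsto(z+m_i)/(z+n_j)$. On the affine
line it is ramified only at $-m_i$ and $-n_j$. Our sum is the sum of the Frobenius traces of
\[
\mathcal G=\mathcal F_{11}\otimes\mathcal F_{12}^\vee\otimes\mathcal F_{21}^\vee
\otimes\mathcal F_{22}\otimes\mathcal L_\tau
\]
on $\mathcal U=\mathbb A^1\setminus\{-m_1,-m_2,-n_1,-n_2\}$, where $\mathcal L_\tau$ is an
Artin--Schreier sheaf.

Let $G_1$ and $G_2$ be the closed normal subgroups of the geometric fundamental group of
$\mathcal U$ generated by inertia at $-m_1$ and at $-n_1$. The normal subgroup
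$G_0=[G_1,G_2]$ lies in $G_1\cap G_2$. So it acts trivially on every factor of $\mathcal G$
other than $\mathcal F_{11}$.

On $\mathcal F_{11}$ the image of $G_2$ contains a nontrivial unipotent element. By irreducibility
it contains a second one with a different fixed line, so its centralizer consists of scalars.
Since the image of $G_1$ is not scalar, $G_0$ acts nontrivially on $\mathcal F_{11}$. By
irreducibility again, $\mathcal F_{11}$ has no nonzero $G_0$-coinvariants, and therefore neither has
$\mathcal G$. Thus $H^2_c(\mathcal U_{\overline{\mathbb F}_p},\mathcal G)=0$.

The rank and Swan conductors of $\mathcal G$ are bounded, so $\dim H^1_c\ll1$ by the
Grothendieck--Ogg--Shafarevich formula. Deligne's theorem \cite{De} now gives the bound $O(p^{1/2})$.

\smallskip
Case 2. $k=2$. Write $\chi(1+px)=e(\lambda x/p)$ with $p\nmid\lambda$, and open each $K_{ij}$ as a sum
over $y_{ij}$. Sum each of the five variables $z,y_{ij}$ within its class modulo $p$. This shows that
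the sum is bounded by $p^{-4}\cdot p^5=p$ times the number of solutions in $\mathbb F_p$ of
\[
M_iy_{ij}^2+2N_jy_{ij}+N_j=0\quad(i,j=1,2),\qquad
\lambda\sum_{i,j}(-1)^{i+j}\frac{y_{ij}+1}{M_iy_{ij}+N_j}=\tau,
\]
where $M_i=z+m_i$, $N_j=z+n_j$ and $M_iy_{ij}+N_j$ are nonzero. The quadratic equations give
\[
\frac{y_{ij}+1}{M_iy_{ij}+N_j}=-\frac{y_{ij}}{N_j}
=\frac1{M_i}\Big(1\pm\sqrt{\frac{n_j-m_i}{N_j}}\Big).
\]
Choose $w_j\in\overline{\mathbb F}_p$ with $w_j^2=z+n_j$. The last equation becomes
\[
\sum_{i,j}\frac{\delta_{ij}}{w_j(z+m_i)}=\frac{\tau}{\lambda}
\]
for one of the $16$ choices of constants with $\delta_{ij}^2=n_j-m_i\ne0$.

The left side is a rational function of bounded degree on the irreducible conic
$w_1^2-w_2^2=n_1-n_2$. If it were constant, the symmetry $w_1\mapsto-w_1$ would force
$\delta_{11}/(z+m_1)+\delta_{21}/(z+m_2)$ to vanish identically, which is impossible. Hence there are
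$O(1)$ solutions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trilinear}]
Denote the sum by $\Sigma$. Apply Cauchy--Schwarz in $n$, write the two elements of $\mathcal A$ as $h$
and $h+l$, and put $m=n+h$. With $\alpha$ extended by zero, this gives
\[
|\Sigma|^2\ll R\sum_{l}\sum_m\Big|\sum_{h:\,|m-h|\le R}\alpha_h\overline{\alpha_{h+l}}
K(m,m-h)\overline{K(m+l,m-h)}\Big|.
\]
Here $l\in\mathcal A-\mathcal A$, and $m$ lies in an interval of length $O(R)$. A second application of
Cauchy--Schwarz, in $(l,m)$, yields
\[
|\Sigma|^4\ll BR^3\sum_{l}\sum_{h,h'\in\mathcal A}
\Big|\sum_{z\in I(h,h')}K_{11}(z)\overline{K_{12}(z)}\,\overline{K_{21}(z)}K_{22}(z)\Big|,
\]
where $(m_1,m_2,n_1,n_2)=(0,l,-h,-h')$ and $I(h,h')$ is an interval of length at most $2R$.

The terms with $l=0$ or $h=h'$ contribute $O(q_2^\eps B^2R)$ to the sum over $l,h,h'$. For the other terms,
completion and Lemma \ref{correlation} bound the inner sum by
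\[
q_2^{1/2+\eps}(1+R/q_2)(l,q_2)(h-h',q_2).
\]
Since the common difference of $\mathcal A$ is prime to $q_2$, the greatest common divisors are
$O(q_2^\eps)$ on average. Hence
\[
|\Sigma|^4\ll q_2^\eps BR^3\big(B^2R+B^3q_2^{1/2}+B^3Rq_2^{-1/2}\big).\qedhere
\]
\end{proof}

\section{A hybrid Weyl bound for $\mathrm{GL}_2$ $L$-functions}

We now prove Theorems \ref{divisor} and \ref{factor}. We may assume that $Q$ is large. By the approximate
functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK} and a smooth partition of unity, it is
enough to prove the stated bounds for $|\mathscr S(N)|/\sqrt N$, where $N\le Q^{1+\eps}$ and
\[
\mathscr S(N)=\sum_{n\ge1}\overline{\lambda_g(n)}\,a_n,\qquad a_n=\chi(n)n^{-it}V(n/N).
\]
Here $V\in C_c^\infty(1,2)$ satisfies $V^{(j)}\ll_j1$, and for convenience we have replaced $g$ by its dual
form. Fix a factorization $q=q_1q_2$, for the moment arbitrary, and a parameter $1\le W\le T$.

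\subsection{Poincar\'e series and amplification}

For $(\ell,qD)=1$ let $\Delta_\ell$ be the set of integer matrices
$\gamma=\left(\begin{smallmatrix}u&*\\ C&v\end{smallmatrix}\right)$ of determinant $\ell$ with $Dq_2\mid C$.
Thus $\Gamma=\Delta_1=\Gamma_0(Dq_2)$. For $j\in\mathbb Z$ put
\[
(F|_j\gamma)(z)=\xi(u)\Big(\frac{Cz+v}{|Cz+v|}\Big)^{-\kappa-2j}F(\gamma z).
\]
On square-integrable $\Gamma$-invariant functions, with the measure $\dd x\,\dd y/y^2$, we have the Hecke operators
$\mathsf T_\ell F=\ell^{-1/2}\sum_{\gamma\in\Gamma\backslash\Delta_\ell}F|_j\gamma$. They satisfy
\begin{equation}\label{hecke}
\mathsf T_\ell^*=\overline\xi(\ell)\mathsf T_\ell,\qquad
\mathsf T_{\ell_1}\mathsf T_{\ell_2}=\mathsf T_{\ell_1\ell_2}+\mathbf 1_{\ell_1=\ell_2}\,\xi(\ell_1)
\quad(\ell_1,\ell_2\text{ prime}).
\end{equation}

The function $\mathbf g=y^{\kappa/2}g$ is invariant for $j=0$, and $\|\mathbf g\|^2\ll q_2^{1+\eps}$. For $n\ge1$
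its $n$-th Fourier coefficient is $\lambda_g(n)n^{-1/2}\mathcal W(ny)$, where $\mathcal W$ is a fixed, nonzero,
real-valued analytic function. Choose a real $\psi\in C_c^\infty(1,2)$ with
$\int\psi(y)\mathcal W(y)y^{-2}\dd y=1$, and set
\[
\Psi(x+iy)=\sum_{n\ge1}\frac{a_n}{\sqrt n}\psi(ny)e(nx),\qquad
\mathcal P_j=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\Psi|_j\gamma .
\]
Unfolding gives $\langle\mathcal P_0,\mathbf g\rangle=\mathscr S(N)$.

Fix an even $\omega\in C_c^\infty(-1/10,1/10)$ with $\widehat\omega\ge0$ and $\widehat\omega(0)=1$, and define
\[
\mathcal M(\ell)=\frac1{NW}\sum_{j\in\mathbb Z}\widehat\omega(j/W)
\langle\mathsf T_\ell\mathcal P_j,\mathcal P_j\rangle .
\]
By Cauchy--Schwarz and positivity,
\begin{equation}\label{noamp}
|\mathscr S(N)|^2/N\ll Q^\eps q_2W\mathcal M(1).
\end{equation}

For the amplified version let $Q^\eps\le L\le q^{1/4}$, and let $\mathcal L$ be the set of primes in $(L,2L]$ not
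dividing $qD$. Over all primes in $(L,2L]$ we have $\sum|\lambda_g(\ell)|^2\gg L/\log L$, by the prime number
theorem for $L(s,g\times\overline g)$. We also have $\sum|\lambda_g(\ell)|^4\ll L^{1+\eps}$, by Rankin--Selberg theory
for the adjoint lift \cite{GJ}. H\"older's inequality gives
$\sum_{\ell\in\mathcal L}|\lambda_g(\ell)|\gg L^{1-\eps}$, since the $O(\log Q)$ omitted primes are negligible.

As in \cite{FKM}, choose $|x_\ell|=1$ with $x_\ell\lambda_g(\ell)=|\lambda_g(\ell)|$. Apply Cauchy--Schwarz to
$\langle\sum_{\ell\in\mathcal L}x_\ell\mathsf T_\ell\mathcal P_0,\mathbf g\rangle$, add the terms $j\neq0$ by positivity,
and expand by \eqref{hecke}. We obtain
\begin{equation}\label{amp}
\frac{|\mathscr S(N)|^2}{N}\ll Q^\eps\frac{q_2W}{L^2}
\Big(L\mathcal M(1)+\Big|\sum_{L^2<\ell\le4L^2}\alpha_\ell\mathcal M(\ell)\Big|\Big),
\end{equation}
where $|\alpha_\ell|\le2$, and $\alpha_\ell=0$ unless $(\ell,qD)=1$.

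We compute $\mathcal M(\ell)$ by unfolding:
\[
\langle\mathsf T_\ell\mathcal P_j,\mathcal P_j\rangle=\ell^{-1/2}\sum_{\gamma\in\Gamma_\infty\backslash\Delta_\ell}
\int_0^\infty\!\!\int_0^1(\Psi|_j\gamma)\,\overline\Psi\,\frac{\dd x\,\dd y}{y^2}.
\]
The matrices with $C=0$ give a constant times $\sum_{uv=\ell}\xi(u)\sum_ma_{vm}\overline{a_{um}}$, which is
$O(N\ell^{-1/2+\eps})$. For $C>0$ we group $v$ by its class modulo $C$, which extends the integral to the whole upper
half-plane. In the term containing $a_m\overline{a_n}$ we then substitute $Cz+v=\sqrt{\ell m/n}\,\rho e^{i\theta}$.
Poisson summation in $j$ gives
\begin{equation}\label{kloost}
\begin{split}
\mathcal M(\ell)=\frac1N\sum_{Dq_2\mid C}\frac1C\sum_{m,n}a_m\overline{a_n}\,
\Phi\Big(\frac{\sqrt{\ell mn}}{C}\Big)
\sum_{\substack{u,v\bmod C\\ uv\equiv\ell}}\xi(u)e\Big(\frac{um+vn}C\Big)\\
+O(\ell^{-1/2+\eps}),
\end{split}
\end{equation}
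where, with $\Omega(\theta)=e^{-i\kappa\theta}\{\omega(W\theta/\pi)+\omega(W-W\theta/\pi)\}$,
\[
\Phi(X)=\frac1X\int_0^\pi\!\!\int_0^\infty\Omega(\theta)\psi\Big(\frac{X\sin\theta}\rho\Big)\psi(X\rho\sin\theta)
e\big(-X(\rho+\rho^{-1})\cos\theta\big)\frac{\dd\rho\,\dd\theta}{\rho\sin^2\theta}.
\]

\begin{lemma}\label{kernel}
We have $\Phi(X)=X^{-1/2}\sum_\pm e(\pm2X)w_\pm(X)$, where $w_\pm(X)=0$ for $X\le3W$, and
$X^jw_\pm^{(j)}(X)\ll_j1$ uniformly in $W$.
\end{lemma}

\begin{proof}
On the support of the integrand we have $\rho\asymp1$, $y:=X\sin\theta\in(1,2)$ and $\sin\theta<1/(3W)$. Thus $X>3W$.
Near each of $\theta=0$ and $\theta=\pi$ we take $y$ and $\eta=\rho^{1/2}-\rho^{-1/2}$ as variables. The phase becomes
$\pm(2+\eta^2)\sqrt{X^2-y^2}$, and $\sqrt{X^2-y^2}-X$ stays bounded under all powers of $X\partial_X$. Hence
\[
\Phi(X)=\sum_\pm e(\pm2X)\int A_\pm(\eta,X)e(\pm X\eta^2)\,\dd\eta,
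\]
where $A_\pm$ is supported in $|\eta|\le1$ and $\partial_\eta^i(X\partial_X)^jA_\pm\ll_{i,j}1$. By Plancherel's formula
the integral equals
\[
e(\pm1/8)(2X)^{-1/2}\int\widehat A_\pm(\zeta,X)e\Big(\mp\frac{\zeta^2}{4X}\Big)\dd\zeta ,
\]
and the lemma follows.
\end{proof}

\subsection{Application of Poisson summation}

In \eqref{kloost} write $s=(C,q)$, $C=sc$ and $q=sP$. The conditions on $C$ become
\begin{equation}\label{conds}
P\mid q_1,\qquad c\ge1,\qquad D\mid c,\qquad (c,P)=1 .
\end{equation}
Since $\chi$ is primitive,
\[
\chi(m)\overline\chi(n)=\frac1q\sum_{x,y\bmod q}\overline\chi(x)\chi(y)e\Big(\frac{xm-yn}q\Big).
\]
After Poisson summation in $m$ and $n$, the variables $u,v$ run over all integers with $uv\equiv\ell\bmod C$. The dual
frequencies are $a/(qc)$ and $d/(qc)$, where
\[
a=Pu+cx,\qquad d=Pv-cy .
\]
Then $ad-bc=P^2\ell$ for an integer $b$, and $P^2(uv-\ell)=c(b+ay-dx-cxy)$. Also $\xi(u)=\xi(a)\overline\xi(P)$. Therefore
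\begin{equation}\label{matrices}
\mathcal M(\ell)=\sum_{P\mid q_1}\overline\xi(P)\Big(\frac Pq\Big)^{1/2}
\sum_{ad-bc=P^2\ell}\xi(a)\,\mathfrak C\,\mathcal J_{a,d}\Big(\frac N{qc},P^2\ell\Big)+O(\ell^{-1/2+\eps}),
\end{equation}
with $c$ subject to \eqref{conds}. Here
\[
\mathcal J_{a,d}(\nu,h)=\nu\iint V(x)\overline{V(y)}(x/y)^{-it}\,\Phi\big(\nu\sqrt{hxy}\big)e(\nu ax+\nu dy)\,\dd x\,\dd y,
\]
and $\mathfrak C=s^{-1/2}\sum\overline\chi(x)\chi(y)$, summed over $x,y\bmod q$ with
\[
a\equiv cx,\quad d\equiv-cy\pmod P,\qquad b+ay-dx-cxy\equiv0\pmod{Pq}.
\]

These conditions are local. Write $\chi=\prod\chi_p$, and let $p^k\,\|\,q$ and $p^j\,\|\,s$. Then
$\mathfrak C=\prod_{p\mid q}\mathfrak C_p$, where
\begin{align}
\mathfrak C_p&=p^{-k/2}\sum_{y\bmod p^k}\chi_p(y(cy+d))\overline{\chi_p}(ay+b)&&\text{if }p\nmid P,\label{C1}\\
\mathfrak C_p&=p^{-j/2}\sum_{\substack{u,v\bmod p^j\\ uv\equiv\ell}}\overline{\chi_p}(a-Pu)\chi_p(Pv-d)&&\text{if }p\mid P.\label{C2}
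\end{align}
For \eqref{C1} we solve $x(cy+d)\equiv ay+b$, noting that $p$ cannot divide both $cy+d$ and $ay+b$. For \eqref{C2} we
return to the variables $u,v$, using $p\nmid c$. Lemma \ref{local} gives
\begin{equation}\label{Cbound}
\mathfrak C\ll q^\eps(a,d,q)^{1/2}(bc,q)^{3/4}.
\end{equation}

\subsection{Analysis of the integral $\mathcal J$}

\begin{lemma}\label{integral}
Let $a,d\in\mathbb R$ and $\nu,h>0$, and put $X=\nu\sqrt h$. Then $\mathcal J_{a,d}(\nu,h)=0$ unless $X\ge W$. For all
$i,j,A\ge0$ we have
\begin{align}
(\nu\partial_\nu)^i(h\partial_h)^j\mathcal J_{a,d}(\nu,h)&\ll_{i,j}\frac{X^{j+1/2}}{T\sqrt h},\label{Jder}\\
\mathcal J_{a,d}(\nu,h)&\ll_A\frac{X^{1/2}}{T\sqrt h}
\Big(1+\frac{\nu^2|ad-h|}{T^2+X}+\frac{\nu(|a|+|d|)}{T+X}\Big)^{-A}.\label{Jdecay}
\end{align}
\end{lemma}

\begin{proof}
The vanishing follows from Lemma \ref{kernel}. Call a smooth function on $\mathbb R^2$ admissible if it is supported in
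$[1,2]^2$ and each of its derivatives is $O(1)$. Put $E=(x/y)^{-it}e(\pm2X\sqrt{xy})$ and
\[
I(F)=\iint F(x,y)E(x,y)e(\nu ax+\nu dy)\,\dd x\,\dd y .
\]
By Lemma \ref{kernel}, $\mathcal J$ is a sum of two terms $(X/h)^{1/2}I(F)$ with $F$ admissible. The operator
$X^{-1}h\partial_h$ preserves this shape. So does $\nu\partial_\nu$, because after the substitution
$(x,y)\to(x/\nu,y/\nu)$ it acts only on $V$ and on a power of $\nu$.

Thus \eqref{Jder} follows once we show that $I(F)\ll1/T$. Put $x=\rho e^\theta$ and $y=\rho e^{-\theta}$, and integrate in
$\rho$. Then
\[
I(F)=\int G(\theta,f(\theta))e^{-2it\theta}\dd\theta,\qquad f(\theta)=\pm2X+\nu ae^\theta+\nu de^{-\theta},
\]
where $G$ is smooth, compactly supported in the first variable and uniformly Schwartz in the second. Since $f$ has at most
two intervals of monotonicity, $G(\theta,f(\theta))$ has total variation $O(1)$. Hence $I(F)\ll1/T$.

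Next, a direct computation, in which the terms containing $tX$ cancel, gives
\[
\partial_x\partial_yE=\Big(-4\pi^2X^2+\frac{t^2}{xy}\pm\frac{\pi iX}{\sqrt{xy}}\Big)E .
\]
Also $\partial_xE/E$ and $\partial_yE/E$, with all their derivatives, are $O(T+X)$. Integration by parts therefore gives
\begin{gather*}
(\nu^2ad-X^2)I(F)=(T^2+X)I(F_1),\\
\nu aI(F)=(T+X)I(F_2),\qquad \nu dI(F)=(T+X)I(F_3),
\end{gather*}
with $F_1,F_2,F_3$ admissible. Iterating these identities proves \eqref{Jdecay}.
\end{proof}

\subsection{Estimates for the terms with $abd=0$}

We assume from now on that $\ell\ll q$. If $p\mid P$, then \eqref{C2} vanishes unless $p\nmid ad$, and in that case
$p\nmid bc$ as well. So terms with $abd=0$ occur in \eqref{matrices} only for $P=1$.

If $b=0$, then $ad=\ell$, and $|\mathfrak C|\le q^{-1/2}(c,q)$ by Lemma \ref{local}(1). Here $X=c_0/c$ with
$c_0=N\sqrt\ell/q$. These terms contribute
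\[
\ll\frac{Q^\eps}{qT\sqrt\ell}\sum_{c\le c_0}(c,q)\Big(\frac{c_0}c\Big)^{1/2}\ll\frac{Q^\eps}q .
\]

If $ad=0$, then $bc=-\ell$. By \eqref{Jdecay} we may assume that $X\ll Q^\eps T$ and $|a|+|d|\ll Q^\eps T\sqrt\ell/X$.
By \eqref{Cbound}, each of the $O(\ell^\eps)$ values of $c$ contributes
\[
\ll\frac{Q^\eps X^{1/2}}{T\sqrt{q\ell}}\Big(q^{1/2}+\frac{T\sqrt\ell}X\Big)\ll Q^\eps(\ell^{-1/2}+q^{-1/2}).
\]

For the remaining terms let $\ell\asymp L^2$, where we take $L=1$ when $\ell=1$. We split the sum over $c$ into $O(\log Q)$
dyadic ranges $NPL/(qc)\asymp Z$ with $Z\ge W$. In such a range $X\asymp Z$. By \eqref{Jdecay} we may impose $|bc|\le R$, where
\begin{equation}\label{Rdef}
R=Q^\eps(PL)^2\frac{T^2+Z}{Z^2},\qquad\text{so that}\quad(PL)^2\le ZR\ll Q^\eps(PLT)^2 .
\end{equation}
Let $\mathcal O_{P,Z}(\ell)$ be the inner sum in \eqref{matrices}, restricted to this range of $c$, to $|bc|\le R$ and to
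$abd\ne0$. We have shown that
\begin{equation}\label{split}
\mathcal M(\ell)=\sum_{P\mid q_1}\sum_Z\overline\xi(P)\Big(\frac Pq\Big)^{1/2}\mathcal O_{P,Z}(\ell)+O(Q^\eps\ell^{-1/2}).
\end{equation}
In $\mathcal O_{P,Z}(\ell)$ we have $\mathcal J\ll Z^{1/2}/(PLT)$. We write $m=ad$ and $n=bc$ throughout.

\subsection{Estimation of $\mathcal M(1)$}

Since $(a,d,q)^2\mid(m,q^2)$, the bound \eqref{Cbound}, the divisor bound and H\"older's inequality give
\[
\mathcal O_{P,Z}(1)\ll\frac{Q^\eps Z^{1/2}}{PT}\sum_{\substack{m-n=P^2,\ mn\ne0\\ |n|\le R}}(m,q^2)^{1/4}(n,q)^{3/4}
\ll\frac{Q^\eps Z^{1/2}}{PT}(R+P^2)^{1/4}R^{3/4}.
\]
Inserting the value of $R$, and using $Z\ge W$ and $W\le T$, we get
\[
\mathcal O_{P,Z}(1)\ll Q^\eps P\Big(\frac T{Z^{3/2}}+\frac{T^{1/2}}Z+\frac1T\Big)\ll\frac{Q^\eps PT}{W^{3/2}} .
\]
Hence, by \eqref{split},
\begin{equation}\label{M1}
\mathcal M(1)\ll Q^\eps\big(1+q_2^{-1/2}q_1TW^{-3/2}\big).
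\end{equation}

\subsection{Estimation of the amplified sum}

\begin{lemma}\label{key}
Let $W=1$ and $Y=q_1T$. Suppose that $(q_1,q_2)=1$, that $q_2$ is cube-free, that $L\le q_2^{1/4}$, and that $p^2\ge L$ for
every prime $p\mid q_2$. Then
\[
\sum_{L^2<\ell\le4L^2}\alpha_\ell\mathcal M(\ell)\ll Q^\eps\Big(L+q_2^{-1/2}L^{5/2}\big(Y+q_2^{1/8}Y^{1/2}\big)\Big).
\]
\end{lemma}

\begin{proof}
Fix $P$ and $Z$, and put $r=q_1/P$. We may assume that $R\ge1$. Write $\mathfrak C=\mathfrak C'\mathfrak C''$, where
$\mathfrak C'$ and $\mathfrak C''$ are the products of the $\mathfrak C_p$ over $p\mid q_1$ and $p\mid q_2$ respectively. Trivially
$|\mathfrak C'|\le r^{1/2}$. We claim that
\begin{equation}\label{claim}
\sum_\ell\alpha_\ell\mathcal O_{P,Z}(\ell)\ll Q^\eps\frac{(rZ)^{1/2}}{PLT}\,L^2R\,\sigma,\qquad
\sigma=\Big(\frac{Zr^2}{L^2}+\frac{Zq_2^{1/2}}R\Big)^{1/4}.
\end{equation}

Case 1. \emph{The terms with $(mn,q_2)>1$.} Fix $\ell$. Let $q_*$ be the product of the primes dividing $q_2$, and put
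$m_*=(m,q_*^2)$ and $n_*=(n,q_*^2)$. These are coprime, because $m-n=P^2\ell$ is prime to $q_2$. By Lemma \ref{local}(1),
\[
\mathfrak C''\ll Q^\eps\prod_{p^2\mid m_*}p^{1/2}\prod_{p^2\mid n_*}p
\le Q^\eps\min\big\{m_*n_*L^{-1/2},\ m_*^{1/4}n_*^{1/2}\big\}.
\]
For the first bound in the minimum we used that $m_*n_*$ has a prime factor, and that this factor is at least $L^{1/2}$.

There are $O(Q^\eps)$ pairs $(m_*,n_*)$, and each occurs for $O(R/(m_*n_*)+1)$ values of $n$. Moreover $n_*\le R$, and
$m_*\ll R+(PL)^2\ll ZR$ by \eqref{Rdef}. So the sum of $|\mathfrak C''|$ over these matrices is
\[
\ll Q^\eps\big(RL^{-1/2}+Z^{1/4}R^{3/4}\big)\ll Q^\eps R\sigma,
\]
as required for \eqref{claim}.

\smallskip
Case 2. \emph{The terms with $(mn,q_2)=1$.} Let $\chi_2$ be the component of $\chi$ modulo $q_2$. The substitution
$y\to d\overline cy$ in \eqref{C1} gives
\[
\mathfrak C''=\chi_2(d)^2K(m,n).
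\]
Since $K(m,n)=0$ when $(mn,q_2)>1$, the coprimality condition may now be dropped. It remains to separate the variables in
$\mathfrak C'$ and $\mathcal J$.

Put $B=\lceil L^2/(Zr^2)\rceil$. Split the integers $\ell\in(L^2,4L^2]$ into $O(L^2/B)$ arithmetic progressions of difference
$r^2$, each with at most $B$ terms. Each progression has diameter at most $L^2/Z$. Fix one of them, and fix the values of $(b,r)$
and $(c,r)$, for which there are $O(Q^\eps)$ choices.

Then $\mathfrak C'$ depends only on $(a,d)$. For the factors \eqref{C2} this is clear, since $p^j\mid r$. For a factor \eqref{C1}
with $p\mid q_1$ we have $p^k\,\|\,r$. Scaling $y$ shows that this factor is unchanged when $(b,c)$ is replaced by
$(b\overline w,cw)$, for any unit $w$ modulo $p^k$. If $p^k\mid b$, we can in this way replace $(b,c)$ by the pair formed by $0$ and
$\gcd(c,p^k)$. If $p^i\,\|\,b$ with $i<k$, we can replace it by the pair formed by $p^i$ and $(ad-P^2\ell)/p^i$. As $\ell$ is fixed
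modulo $p^{2k}$, in both cases the new pair modulo $p^k$ depends only on $(a,d)$.

Next, for fixed $(a,d)$, regard $\mathcal J_{a,d}(N/(qc),P^2\ell)$ as a function of $\log c$ and $Z\log\ell$. These variables lie in
intervals of bounded length. By \eqref{Jder}, all derivatives with respect to them are $O(Z^{1/2}/(PLT))$ on any fixed
enlargement of these intervals. Multiply by a smooth cutoff and expand in a double Fourier series. The coefficients depend only on
$(a,d)$ and decay rapidly, uniformly in $(a,d)$. Each exponential is a function of $c$ times a function of $\ell$.

Now collect the pairs $(a,d)$ with $ad=m$ and the pairs $(b,c)$ with $bc=n$. By the divisor bound, the contribution of our progression
is a linear combination of sums as in Proposition \ref{trilinear}, with coefficients of total size $O(Q^\eps(rZ)^{1/2}/(PLT))$. The
variable $h=P^2\ell$ lies in a progression of $B$ terms. Its difference $q_1^2$ is prime to $q_2$, and its diameter is at most
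$(PL)^2/Z\le R$. Since $1/B\le Zr^2/L^2$ and $q_2^{-1/2}\le L^{-2}$, each such sum is $O(Q^\eps BR\sigma)$. Summing over the
$O(L^2/B)$ progressions proves \eqref{claim}.

\smallskip
By \eqref{Rdef}, we have $Z^{3/4}R\ll Q^\eps(PLT)^2$ and $(ZR)^{3/4}\ll Q^\eps(PLT)^{3/2}$. Since $P/q=1/(rq_2)$, it follows from
\eqref{claim} that
\[
\Big(\frac Pq\Big)^{1/2}\sum_\ell\alpha_\ell\mathcal O_{P,Z}(\ell)
\ll Q^\eps q_2^{-1/2}L^{5/2}\big(r^{1/2}PT+q_2^{1/8}(PT)^{1/2}\big).
\]
As $rPT=Y$, the lemma follows from \eqref{split}.
\end{proof}

\subsection{Conclusion}

To prove Theorem \ref{divisor}, take $W=q_1T/Y$. Then \eqref{noamp} and \eqref{M1} give
\[
|\mathscr S(N)|^2/N\ll Q^\eps\big(q_2W+q_2^{1/2}q_1TW^{-1/2}\big)=Q^\eps\big(Q/Y+(QY)^{1/2}\big).
\]

We turn to Theorem \ref{factor}. Moving a prime power $p^k\,\|\,q_2$ into $q_1$ only strengthens the assertion, provided that $q_1$
stays at most $Q^{1/3}$. We may therefore assume that $p^2>Q^{1/3}/q_1$ for every $p\mid q_2$. If $q_1T\ge Q^{1/3}$, we apply
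Theorem \ref{divisor} with $Y=Q^{1/3}$.

Otherwise take $W=1$ and $Y=q_1T$, so that $Q=q_2Y$ and $Y^2<q_2$. Choose
\[
L=\min\big\{q_2^{1/3}Y^{-2/3},\ q_2^{1/4}Y^{-1/3}\big\}\ge1 .
\]
Then $L\le q_2^{1/4}$, and $L\le Q^{1/3}/Y<p^2$ for every $p\mid q_2$. If $L\ge Q^\eps$, then \eqref{amp}, \eqref{M1} and
Lemma \ref{key} yield
\[
\frac{|\mathscr S(N)|^2}N\ll Q^\eps\Big(\frac{q_2}L+q_2^{1/2}YL^{1/2}+q_2^{5/8}(YL)^{1/2}\Big).
\]
If $L<Q^\eps$, the same estimate follows from \eqref{noamp} and \eqref{M1}. With our choice of $L$ the right side is
\[
\ll Q^\eps\big((q_2Y)^{2/3}+q_2^{3/4}Y^{1/3}\big).
\]
This proves Theorem \ref{factor}, and with it Theorem \ref{main}.

\appendix
\section{Estimates for character sums}

\begin{lemma}\label{local}
Let $\chi$ be primitive modulo $p^k$ and let $a,b,c,d$ be integers. The implied constants below are absolute.

(1) Suppose that $p\nmid ad-bc$, and put
\[
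S=p^{-k/2}\sum_{y\bmod p^k}\chi(y(cy+d))\overline\chi(ay+b).
\]
If $k=1$, then $S\ll(a,d,p)^{1/2}(b,c,p)^{1/2}$. If $k\ge2$, then $S\ll(bc,p^k)^{3/4}$. If $k=2$, then $S\ll p$, and $S\ll1$ unless
$p^2\mid bc$. If $b=0$, then $|S|\le p^{-k/2}(c,p^k)$.

(2) Suppose that $0\le j<k$, $p^{k-j}\,\|\,P$ and $p\nmid\ell$. Then
\[
\sum_{\substack{u,v\bmod p^j\\ uv\equiv\ell}}\overline\chi(a-Pu)\chi(Pv-d)\ll p^{j/2}.
\]
\end{lemma}

\begin{proof}
If $b=0$ in (1), we expand $\chi(cy+d)$ in additive characters. This shows that $p^{k/2}S$ is $\overline\chi(a)\chi(d)$ times the
Ramanujan sum of $c$ modulo $p^k$.

If $k=1$, consider the divisor of $y(cy+d)/(ay+b)$ on $\mathbb P^1$ over $\mathbb F_p$. It has a point of multiplicity $\pm1$ unless
$p\mid(a,d)$ or $p\mid(b,c)$. We use Weil's bound when there is such a point, and the trivial bound otherwise.

In (2) we may assume that $p\nmid ad$. The case $j=0$ is trivial. For $j=1$ the sum is $\overline\chi(a)\chi(-d)$ times a Kloosterman sum
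modulo $p$ with nonzero arguments, and Weil's bound applies.

It remains to treat (1) with $j:=k\ge2$, and (2) with $j\ge2$. Each sum has the form $\sum\chi(f(z))$, where $z$ runs modulo $p^j$ over a
union of classes modulo $p$. On these classes $f'/f=p^{k-j}F/G$, where $G$ is a polynomial with unit values and
\[
F(z)=acz^2+2bcz+bd\quad\text{in (1)},\qquad F(z)=dz^2-2P\ell z+a\ell\quad\text{in (2)}.
\]
The discriminant $\Delta$ of $F$ is $-4bc(ad-bc)$ in (1) and $4\ell(P^2\ell-ad)$ in (2).

We apply $p$-adic stationary phase, as in \cite[Lemmas 12.2 and 12.3]{IK}. Put $i=\lfloor j/2\rfloor$. Shifting $z$ by multiples of
$p^{j-i}$ shows that only those $z$ with $F(z)\equiv0\bmod p^i$ contribute. A quadratic congruence has
$O(p^{\min\{i,\lfloor\delta/2\rfloor\}})$ solutions modulo $p^i$, where $\delta=\mathrm{ord}_p(\Delta/4)$. So the sum is
\begin{equation}\label{crude}
\ll p^{\lceil j/2\rceil+\lfloor\min\{j,\delta\}/2\rfloor}.
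\end{equation}

If $\delta=0$, the sum is $O(p^{j/2})$. For even $j$ or $p\le3$ this is contained in \eqref{crude}. For odd $j$ and $p\ge5$, the roots of
$F$ are simple, and each of the at most two classes contributes $p^i$ times a nondegenerate quadratic Gauss sum modulo $p$. This proves
(2), and also (1) when $p\nmid bc$.

Finally, let $\delta\ge1$ in (1), and put $\delta'=\min\{k,\delta\}$. Then $1/2+\lfloor\delta'/2\rfloor\le3\delta'/4$, so \eqref{crude}
gives $S\ll(bc,p^k)^{3/4}$. For $k=2$ it gives $S\ll p^{\lfloor\delta'/2\rfloor}$.
\end{proof}

\end{document}
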